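\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Presupposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Mp}{\mathcal{M}_{+}}
\newcommand{\err}{\mathfrak{e}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\pair}[2]{\left\langle#1,#2\right\rangle}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Soliton resolution]{Soliton Resolution for Sobolev $H^{s}$-metrics on the Diffeomorphism Group of the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{58D05, 35Q53, 35B40, 35C08}

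\begin{abstract}
For every real $s\ge1$, the velocity of a geodesic of the right-invariant $H^{s}$-metric on the diffeomorphism group of the line splits into a sum of solitons as $t\to\infty$, provided that its momentum is summable and no positive momentum lies to the left of negative momentum. For nonnegative momentum the same holds for a large class of kernels, including the Gaussian. The proof does not use complete integrability.
\end{abstract}
\maketitle

\section{Introduction}

The Camassa--Holm equation~\cite{CH} governs the geodesics of the right-invariant $H^{1}$-metric on the diffeomorphism group in one dimension~\cite{Kou}. For a general inertia operator with Green function $G$, the Eulerian velocity $u$ and the momentum $m$ of a geodesic satisfy
\begin{equation}\label{eq:euler}
  m_{t}+um_{x}+2u_{x}m=0,\qquad u=G*m .
\end{equation}
The $H^{s}$-metric corresponds to the Green function $G_{s}$ of $\Lambda^{2s}=(1-D^{2})^{s}$, which we rescale so that $G_{s}(0)=1$. Escher and Kolev~\cite{EK} proved that this metric is geodesically complete on the circle for $s>3/2$. Their theorem has been extended to $\RR^{d}$~\cite{BEK,BV} and to $s=3/2$~\cite{BKP}, and breakdown below the critical index is studied in~\cite{BPV,Frac}. These results tell us whether a geodesic exists for all time. They do not tell us what becomes of it.

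On the line, if $G(0)=1$, equation~\eqref{eq:euler} has the travelling waves
\[
  u=p\,G(x-pt),\qquad m=p\,\delta_{pt}.
\]
We call them \emph{solitons}; they are the \emph{pulsons} of Fringer and Holm~\cite{FH}. These authors observed numerically that confined initial data break up into a train of such waves, ordered by height, whether or not the equation is integrable. They conjectured that these waves dominate the initial value problem for most kernels $G$. For the Camassa--Holm kernel $G_{1}=e^{-\abs{x}}$, the splitting was proved by Eckhardt and Teschl~\cite{ET} by inverse spectral theory. No such tool is known for $s\ne1$, and already for $G=2e^{-\abs{x}}-e^{-2\abs{x}}$ the equation fails the usual tests of integrability~\cite{HH}. To our knowledge, the splitting has not been established for~\eqref{eq:euler} with any non-integrable kernel. We prove the following.

\begin{thm}\label{thm:main}
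Let $s\ge1$ and $0\ne u_{0}\in H^{\infty}(\RR)$. Suppose that $\Lambda^{2s}u_{0}\in L^{1}(\RR)$ and that, for some $z_{0}\in[-\infty,\infty]$,
\begin{equation}\label{eq:sign}
  \Lambda^{2s}u_{0}\le0\ \text{ on }(-\infty,z_{0}),\qquad
  \Lambda^{2s}u_{0}\ge0\ \text{ on }(z_{0},\infty).
\end{equation}
Then the $H^{s}$-geodesic with initial velocity $u_{0}$ exists for all $t\ge0$. There are a finite or countable family of real numbers $p_{j}\ne0$ with $\sum\abs{p_{j}}<\infty$, and piecewise affine paths $q_{j}$ with $\dot q_{j}(t)\to p_{j}$ and $\abs{q_{i}(t)-q_{j}(t)}\to\infty$ for $i\ne j$, such that
\begin{equation}\label{eq:resolution}
  \lim_{t\to\infty}\Big\Vert u(t)-\sum_{j}p_{j}\,G_{s}(\cdot-q_{j}(t))\Big\Vert_{H^{\sigma}}=0
  \qquad\text{for all }\sigma<2s-\tfrac12 .
\end{equation}
Moreover $\norm{u_{0}}_{H^{s}}^{2}=\norm{G_{s}}_{H^{s}}^{2}\sum p_{j}^{2}$, and $\norm{u(t)}_{H^{\sigma}}\to\infty$ for all $\sigma\ge2s-\frac12$. If $\Lambda^{2s}u_{0}$ does not change sign, there are infinitely many solitons.
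\end{thm}

The mechanism depends very little on the kernel. The next theorem applies under Presupposition~\ref{hyp:kernel} below. Besides the kernels $G_{s}$ with $s\ge1$, it covers $e^{-x^{2}}$, $1/\cosh x$ and the kernel of~\cite{HH}.

\begin{thm}\label{thm:general}
Let $G$ satisfy Presupposition~\ref{hyp:kernel}, and let $(m_{t})_{t\ge0}$ be any nonzero solution of~\eqref{eq:euler} with values in the finite nonnegative measures. Then there are a finite or infinite sequence $p_{1}\ge p_{2}\ge\dots>0$ and piecewise affine paths $q_{j}$ such that, as $t\to\infty$:
\begin{enumerate}
  \item[(a)] $\dot q_{j}\to p_{j}$, $q_{j}-q_{j+1}\to\infty$, and $m_{t}(q_{j}(t)+\cdot)\to p_{j}\delta_{0}$ vaguely;
  \item[(b)] $u(t)-\sum_{j}p_{j}G(\cdot-q_{j}(t))\to0$ in every space $H^{\sigma}(\RR)$ which contains $G$.
\end{enumerate}
We have $\sum p_{j}\le m_{0}(\RR)$ and $\sum p_{j}^{2}=\int G*m_{0}\,dm_{0}$. If $m_{0}$ has no atoms, the sequence is infinite.
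\end{thm}

Neither theorem requires smallness, symmetry or a rate of decay, and the convergence holds along all times. For $s=1$, condition~\eqref{eq:sign} is McKean's necessary and sufficient condition for the absence of breakdown~\cite{McK}. It cannot simply be dropped for $s>3/2$ either, see Remark~\ref{rem:sign}. We do not claim that the speeds $p_{j}$ are distinct, nor that $\sum p_{j}=m_{0}(\RR)$.

The idea of combining a weighted monotonicity formula with a rigidity theorem for limiting solutions is due to Martel and Merle~\cite{MM}. Molinet~\cite{Mol1,Mol2} carried it out for the kernel $e^{-\abs{x}}$ and obtained the asymptotic stability of peakons. He showed that a nonnegative momentum which stays localized for all $t\in\RR$ has support bounded on the right, with an atom at the end point. Theorem~\ref{thm:rigidity} is modelled on this result, and the first step of its proof is his argument. The other two steps replace his use of the corner of $e^{-\abs{x}}$. To pass from rigidity to large data we use a functional which shows that the leading soliton does not erode, and that it acts on the rest of the solution by a force which is summable in time. The solitons can then be removed one after another.

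The paper is organized as follows. Section~\ref{sec:momentum} contains the assumptions on the kernel and the basic identities for the momentum. In Section~\ref{sec:ancient} we prove the rigidity theorem. In Section~\ref{sec:front} we find a soliton at the front of the solution along a sequence of times, and in Section~\ref{sec:emission} we show that it persists and decouples. Both main theorems are proved in Section~\ref{sec:resolution}. Two regularization arguments are collected in Appendix~\ref{app}.

\section{Right-invariant metrics and their momentum}
\label{sec:momentum}

We work on the group of orientation preserving diffeomorphisms $\varphi$ of $\RR$ with $\varphi-\mathrm{id}\in H^{\infty}(\RR)$. The following facts are known, see~\cite{BEK,Kol} and, for the circle, \cite[Section 5]{EK}.

\begin{thm}\label{thm:local}
Let $s\ge1$ and $u_{0}\in H^{\infty}(\RR)$. There is a unique maximal smooth $H^{s}$-geodesic $\varphi$ issuing from the identity with velocity $u_{0}$. Its Eulerian velocity $u=\varphi_{t}\circ\varphi^{-1}$ solves~\eqref{eq:euler} with $G=G_{s}$, and $\norm{u}_{H^{s}}$ is constant. The geodesic can be continued as long as $\norm{u_{x}}_{\infty}$ stays bounded.
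\end{thm}

Most of our arguments use only the following properties of the kernel.

\begin{hyp}\label{hyp:kernel}
The function $G:\RR\to(0,1]$ is even, continuous, of class $C^{1}$ away from $0$, and $G(0)=1$. With $k:=-G'$ on $(0,\infty)$, there are constants $K\ge1$ and $\gamma>0$ such that:
\begin{enumerate}
  \item[(a)] $k(x)>0$ for $x>0$;
  \item[(b)] $G(x)+k(x)\le Ke^{-3\gamma x}$ for $x>0$;
  \item[(c)] $k(x)\,G(y)\le K\,k(y)$ for $0<x\le y$.
\end{enumerate}
\end{hyp}

Condition (c) holds whenever $\log G$ is concave, because $k/G$ is then nondecreasing. We put $g:=1-G$ and $G'(0):=0$. Integrating (c) over $x\in(0,\ell)$, first with $y$ fixed and then with $y=r+x$, we get
\begin{align}
  g(\ell)\,G(y)&\le K\ell\,k(y), && 0<\ell\le y,\label{eq:k1}\\
  g(\ell)\,G(r+\ell)&\le K\big(G(r)-G(r+\ell)\big), && \ell>0,\ r\ge0.\label{eq:k2}
\end{align}

\begin{lem}\label{lem:bessel}
For $s\ge1$, the kernel $G_{s}$ is log-concave and satisfies Presupposition~\ref{hyp:kernel}. Moreover $1-G_{s}(x)\gtrsim x^{2}$ for $\abs{x}\le1$, and $G_{s}\in H^{\sigma}$ if and only if $\sigma<2s-\frac12$.
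\end{lem}

\begin{proof}
The Fourier transform of $G_{s}$ is a positive multiple of $(1+\xi^{2})^{-s}$. This gives the last assertion, and also the lower bound, since $1-G_{s}(x)$ is a positive multiple of $\int(1-\cos x\xi)(1+\xi^{2})^{-s}d\xi$. Let $\Gamma(y)=y^{s-1}e^{-y}$ for $y>0$ and $\Gamma(y)=0$ otherwise. The factorization $1+\xi^{2}=(1+i\xi)(1-i\xi)$ yields
\[
  G_{s}(x)=C\int\Gamma(y)\,\Gamma(y+x)\,dy .
\]
For $s\ge1$ the function $\Gamma$ is log-concave, hence so is $G_{s}$, by Pr\'ekopa's theorem that marginals of log-concave functions are log-concave~\cite{Pre}. This proves (c). It proves (a) as well, because $G_{s}(x)<1$ for $x\ne0$. Finally, $\Gamma$ is bounded and $\int_{x}^{\infty}(\Gamma+\abs{\Gamma'})\lesssim e^{-x/2}$ for $x>0$, which gives (b).
\end{proof}

From now on $G$ satisfies Presupposition~\ref{hyp:kernel}, and a subscript $t$ on a measure or on a flow denotes its value at time $t$. Let $\Mp$ be the set of finite nonnegative measures on $\RR$. Vague and narrow convergence refer to test functions in $C_{0}(\RR)$ and $C_{b}(\RR)$, respectively. For $m\in\Mp$ we define, at every point, $u=G*m$ and $u_{x}=G'*m$. The \emph{mass} of $m$ is $\abs{m}=m(\RR)$ and its \emph{energy} is $E(m)=\pair{m}{u}$. Since $G(1)\sum_{i\in\mathbb{Z}}m([i,i+1))^{2}\le E(m)$, we have
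\begin{equation}\label{eq:schur}
  \sup_{x}\Big(\int e^{-\gamma\abs{x-y}}m(dy)\Big)^{2}
  +\iint e^{-\gamma\abs{x-y}}m(dx)\,m(dy)\lesssim E(m).
\end{equation}
As $G'$ is odd, every $\psi\in L^{1}(m)$ satisfies
\begin{equation}\label{eq:sym}
  -\pair{m}{u_{x}\psi}=\iint_{x<y}\big(\psi(y)-\psi(x)\big)k(y-x)\,m(dx)\,m(dy).
\end{equation}
For $\psi\in C^{1}_{b}(\RR)$ we set
\[
  Q(m,\psi):=\pair{m}{u\psi'-u_{x}\psi}.
\]
By~\eqref{eq:sym}, $\abs{Q(m,\psi)}\lesssim\abs{m}^{2}\norm{\psi'}_{\infty}$, and $Q(m,\psi)\ge0$ if $\psi$ is nondecreasing.

\begin{defn}
A narrowly continuous path $t\mapsto m_{t}\in\Mp$ is \emph{driven by the force} $(f,h)$ if, for every $\psi\in C^{1}_{b}(\RR)$,
\begin{equation}\label{eq:weak}
  \frac{d}{dt}\pair{m_{t}}{\psi}=Q(m_{t},\psi)+\pair{f_{t}}{\psi}+\pair{h_{t}}{\psi'}
\end{equation}
in integrated form. Here $f_{t}$ and $h_{t}$ are measurable families of signed measures whose total variation $\err(t):=\norm{f_{t}}+\norm{h_{t}}$ is locally summable. The path is a \emph{solution} if $f=h=0$. It is an \emph{asymptotic solution} if it is defined on some interval $[T,\infty)$ and $\int_{T}^{\infty}\err\,dt<\infty$.
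\end{defn}

As usual, \eqref{eq:weak} extends to time dependent test functions, with the additional term $\pair{m_{t}}{\partial_{t}\psi}$. The next two lemmas are proved in Appendix~\ref{app}.

\begin{lem}\label{lem:energy}
If $m$ is driven by $(f,h)$, then
\[
  \frac{d}{dt}\abs{m}=\pair{f}{1},\qquad
  \frac{d}{dt}E(m)=2\pair{f}{u}+2\pair{h}{u_{x}}.
\]
In particular, the mass and the energy of a solution are constant, and those of an asymptotic solution have finite limits $P_{\infty}(m)$ and $E_{\infty}(m)$.
\end{lem}

\begin{lem}\label{lem:flow}
Let $m$ be a solution on an interval containing $0$, and let $\varphi_{t}$ be the flow of the Lipschitz vector field $u$. Then $m_{t}$ is the image under $\varphi_{t}$ of the measure
\[
  \exp\Big(-\int_{0}^{t}u_{x}(\tau,\varphi_{\tau}(x))\,d\tau\Big)\,m_{0}(dx).
\]
\end{lem}

We call the integral curves of $u$ \emph{trajectories}. By Lemma~\ref{lem:flow} and the oddness of $G'$, the mass ahead of a trajectory $x(t)$ is nondecreasing:
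\begin{equation}\label{eq:ahead}
  \frac{d}{dt}\,m_{t}\big((x(t),\infty)\big)=\iint_{z\le x(t)<y}k(y-z)\,m_{t}(dz)\,m_{t}(dy)\ge0 .
\end{equation}
If the support of a nonzero solution is bounded above at one time, then $b(t):=\max\supp m_{t}$ is a trajectory, which we call the \emph{front}. The mass $\alpha(t):=m_{t}(\{b(t)\})$ of the front satisfies
\begin{equation}\label{eq:alpha}
  \dot\alpha=\alpha\beta,\qquad \beta(t):=\int_{z<b(t)}k(b(t)-z)\,m_{t}(dz).
\end{equation}

Forces appear when a solution is cut in two. Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,-3]$ and $\chi=1$ on $[-2,\infty)$. Let $m$ be driven by $(f,h)$ and let $q$ be a Lipschitz path. Evaluating $\chi$ and $\chi'$ at $x-q(t)$, we put
\begin{equation}\label{eq:cut}
  \nu=\chi m,\qquad\rho=(1-\chi)m,\qquad v=G*\nu,\qquad w=G*\rho .
\end{equation}
Testing~\eqref{eq:weak} with $\chi\psi$ and $(1-\chi)\psi$ shows that $\nu$ and $\rho$ are driven by
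\begin{equation}\label{eq:forces}
\begin{aligned}
  f^{\nu}&=\chi'(u-\dot q)m-w_{x}\nu+\chi f+\chi'h, & h^{\nu}&=w\nu+\chi h,\\
  f^{\rho}&=\chi'(\dot q-u)m-v_{x}\rho+(1-\chi)f-\chi'h,\quad & h^{\rho}&=v\rho+(1-\chi)h .
\end{aligned}
\end{equation}

\section{The front of an ancient solution}
\label{sec:ancient}

In this section we show that a solution which has come from $-\infty$ at a positive speed is led by an atom.

\begin{thm}\label{thm:rigidity}
Let $\mu$ be a nonzero solution on $(-\infty,0]$, with velocity $u$. Suppose that, for some $c,C>0$,
\begin{equation}\label{eq:decay}
  \mu_{t}([x,\infty))\le Ce^{-\gamma(x-ct)},\qquad t\le0,\ x\in\RR.
\end{equation}
Then $\mu$ has a front $b(t)$, and its mass $\alpha(t)$ satisfies
\begin{equation}\label{eq:rigidity}
  \alpha(t)\ge\alpha_{-}:=\lim_{\tau\to-\infty}\alpha(\tau)\ge\frac{c}{K+1},
  \qquad \liminf_{\tau\to-\infty}u(\tau,b(\tau))=\alpha_{-}.
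\end{equation}
\end{thm}

\begin{proof}
(1) \emph{The support is bounded above.} By~\eqref{eq:decay} and Presupposition~\ref{hyp:kernel}(b),
\[
  (u+\abs{u_{x}})(t,x)\le3\gamma K\int_{0}^{\infty}e^{-3\gamma r}\mu_{t}([x-r,\infty))\,dr\le C'e^{-\gamma(x-ct)} .
\]
Choose $R$ with $C'e^{-\gamma(R-1)}<\gamma c$. Let $t_{1}\le0$, and follow backwards in time a trajectory with $x(t_{1})\ge ct_{1}+R$. As long as $x(t)\ge x(t_{1})-1$, the integral of $u+\abs{u_{x}}$ along it over $[t,t_{1}]$ is less than $1$. By continuity this remains so for all $t\le t_{1}$. Lemma~\ref{lem:flow} now gives
\[
  \mu_{t_{1}}([ct_{1}+R,\infty))\le e\,\mu_{t}([ct_{1}+R-1,\infty)),
\]
and the right-hand side tends to $0$ as $t\to-\infty$. Hence the front exists, and $b(t)\le ct+R$.

(2) \emph{The front is an atom.} Let $x(t)<b(t)$ be a trajectory, and set
\[
  \ell=b-x,\qquad M=\mu_{t}((x,\infty)),\qquad W=\int_{z\le x}G(b-z)\,\mu_{t}(dz).
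\]
For $z\le x$, estimate~\eqref{eq:k2} gives $G(b-z)-G(x-z)\le-K^{-1}g(\ell)G(b-z)$. For $x<z\le b$, we have $G(b-z)-G(x-z)\le g(\ell)$. Therefore
\begin{equation}\label{eq:gap}
  \dot b=u(t,b)\le M+W,\qquad \dot\ell\le g(\ell)\,(M-W/K).
\end{equation}
Fix $t_{1}\le0$ and put $M_{1}=M(t_{1})>0$. By~\eqref{eq:ahead}, $M\le M_{1}$ for $t\le t_{1}$. Choose $\ell_{1}>0$ with $\abs{\mu}G(\ell_{1})\le M_{1}$, and let
\[
  H(\ell)=K\int_{\min(\ell,\ell_{1})}^{\ell_{1}}\frac{dr}{g(r)}\ge0 .
\]
We claim that $\frac{d}{dt}H(\ell)\ge\dot b-(K+1)M_{1}$ for almost all $t\le t_{1}$. Where $\ell<\ell_{1}$, this follows from~\eqref{eq:gap}. Where $\ell\ge\ell_{1}$, the derivative vanishes almost everywhere, while $\dot b\le2M_{1}$. Integrating over $[t,t_{1}]$, we obtain
\[
  H(\ell(t_{1}))\ge b(t_{1})-ct-R-(K+1)M_{1}(t_{1}-t).
\]
Letting $t\to-\infty$ shows that $(K+1)M_{1}\ge c$. Since $x(t_{1})$ may be taken arbitrarily close to $b(t_{1})$, we get $\alpha(t_{1})\ge c/(K+1)$. With~\eqref{eq:alpha}, this proves the first part of~\eqref{eq:rigidity}, and also that
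\begin{equation}\label{eq:beta}
  \int_{-\infty}^{0}\beta\,dt=\log\frac{\alpha(0)}{\alpha_{-}}<\infty .
\end{equation}

(3) \emph{In the remote past the atom is alone.} We claim that $\liminf_{t\to-\infty}W=0$ for each trajectory $x<b$. Otherwise $W\ge W_{*}>0$ on some interval $(-\infty,t_{2}]$. By~\eqref{eq:k1} we have $g(\ell)W\le K\ell\beta$, so that~\eqref{eq:gap} gives
\[
  \dot\ell\le\abs{\mu}\,g(\ell)\le K\abs{\mu}W_{*}^{-1}\beta\,\ell
\]
on this interval. By~\eqref{eq:beta} and Gronwall's lemma, $\ell\ge\ell_{*}>0$ there. Applying~\eqref{eq:k1} with $\ell_{*}$, we find $g(\ell_{*})W_{*}\le K\ell_{*}\beta(t)$ for all $t\le t_{2}$. This contradicts~\eqref{eq:beta} and proves the claim.

It now follows from~\eqref{eq:gap} that $\liminf_{t\to-\infty}u(t,b(t))\le M(t_{1})$ for all $t_{1}\le0$. Letting first $x(t_{1})\uparrow b(t_{1})$ and then $t_{1}\to-\infty$, we see that this lower limit is at most $\alpha_{-}$. The opposite inequality holds because $u(t,b(t))\ge\alpha(t)$.
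\end{proof}

\section{Formation of a soliton}
\label{sec:front}

In this section and the next, $m$ is an asymptotic solution on $[T,\infty)$ with $T\ge1$, and $P$ is an upper bound for its mass. Given $t_{n}\to\infty$ and $x_{n}\in\RR$, we write $m^{n}_{t}:=m_{t_{n}+t}(x_{n}+\cdot)$.

\begin{lem}\label{lem:compact}
A subsequence of $(m^{n})$ converges vaguely, locally uniformly in $t\in\RR$, to a solution $\mu$. If in addition
\begin{equation}\label{eq:leading}
  \lim_{R\to\infty}\limsup_{n\to\infty}m^{n}_{0}([R,\infty))=0,
\end{equation}
then $\pair{m^{n}_{t}}{\psi}\to\pair{\mu_{t}}{\psi}$, locally uniformly in $t$, for all $\psi\in C_{b}(\RR)$ which vanish at $-\infty$.
\end{lem}

\begin{proof}
For $\psi\in C^{1}_{c}(\RR)$, the functions $t\mapsto\pair{m^{n}_{t}}{\psi}$ are equicontinuous by~\eqref{eq:weak}. This gives a convergent subsequence. Moreover $2Q(m,\psi)$ is the integral of
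\[
  (\psi'(x)+\psi'(y))\,G(x-y)-(\psi(x)-\psi(y))\,G'(x-y)
\]
against $m\otimes m$, and this function belongs to $C_{0}(\RR^{2})$. Hence $\mu$ satisfies~\eqref{eq:weak} without force for $\psi\in C^{1}_{c}$, and by dominated convergence for $\psi\in C^{1}_{b}$. Its mass is then constant, so that it is narrowly continuous.

Testing~\eqref{eq:weak} with a function which increases from $0$ to $1$ on $[R,2R]$ gives
\[
  m^{n}_{t}([2R,\infty))\le m^{n}_{0}([R,\infty))+C\abs{t}/R+o(1)
\]
as $n\to\infty$, locally uniformly in $t$. This implies the second assertion.
\end{proof}

\begin{rem}
The same argument shows that every $m_{0}\in\Mp$ is the initial value of a global solution. For a finite sum of atoms, \eqref{eq:weak} reduces to a system of ordinary differential equations. Its solutions are global, because the bound $\abs{u_{x}}\le K\abs{m_{0}}$ keeps the atoms apart and their masses positive. The general case follows by approximation. Uniqueness will not be needed.
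\end{rem}

We call $\mu$ a \emph{limit along} $(t_{n},x_{n})$, and a \emph{leading limit} if~\eqref{eq:leading} holds.

\begin{defn}
Let $a>0$. We say that $(t_{n},x_{n})$ is an \emph{$a$-sequence} if $t_{n}\to\infty$ and, for every $\varepsilon>0$,
\[
  m^{n}_{0}((\varepsilon,\infty))\to0,\qquad\liminf_{n\to\infty}m^{n}_{0}([-\varepsilon,\varepsilon])\ge a .
\]
\end{defn}

A limit along an $a$-sequence is leading and has a front, with $b(0)=0$ and $\alpha(0)\ge a$. Conversely, if a leading limit has a front with $\alpha(t)>0$, then $(t_{n}+t,x_{n}+b(t))$ is an $\alpha(t)$-sequence along the convergent subsequence.

\begin{thm}\label{thm:formation}
If $E_{\infty}(m)>0$, there is a largest number $p>0$ for which a $p$-sequence exists. Every limit along a $p$-sequence is the soliton $\mu_{t}=p\,\delta_{pt}$.
\end{thm}

The proof rests on two lemmas. The first says that energy forces some of the mass to travel at a positive speed.

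\begin{lem}\label{lem:virial}
Let $c>0$ and $\delta\ge0$. If $m_{t}((ct,\infty))\le\delta$ for all large $t$, then $E_{\infty}(m)\le P(c+\delta)$.
\end{lem}

\begin{proof}
Given $\varepsilon>0$, choose $t_{0}$ such that $\int_{t_{0}}^{\infty}\err\le\varepsilon$ and such that, for $t\ge t_{0}$, the hypothesis holds and $E(m_{t})\ge E_{\infty}-\varepsilon$. Take a smooth nonincreasing $\psi:\RR\to[0,1]$, equal to $1$ on some half-line $(-\infty,-R]$, with $\abs{\psi'}\le1$ and $\pair{m_{t_{0}}}{\psi}\le\varepsilon$. Since $Q(m_{t},\psi)\le0$, we have $m_{t}((-\infty,-R])\le2\varepsilon$ for all $t\ge t_{0}$.

Now let $\Phi$ be smooth, with $0\le\Phi\le c+2\varepsilon$, $0\le\Phi'\le1$ and $\Phi'=1$ on $[-\varepsilon,c]$. For large $t_{1}$ and $t_{0}\le t\le t_{1}$, identity~\eqref{eq:sym} and the bound $u\le P$ give
\[
  t_{1}\,Q\big(m_{t},\Phi(\cdot/t_{1})\big)\ge\int_{[-\varepsilon t_{1},ct_{1}]}u\,dm_{t}\ge E_{\infty}-\varepsilon-P(\delta+2\varepsilon).
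\]
We integrate~\eqref{eq:weak} over $[t_{0},t_{1}]$ and let $t_{1}\to\infty$. This yields
\[
  (c+2\varepsilon)(P+\varepsilon)\ge E_{\infty}-\varepsilon-P(\delta+2\varepsilon),
\]
and it remains to let $\varepsilon\to0$.
\end{proof}

The second lemma is a monotonicity formula in the manner of~\cite{MM}. Let $\Psi(x)=1/(1+e^{-\gamma x})$ and $\Psi_{z}=\Psi(\cdot-z)$. Since $\abs{\Psi''}\le\gamma\Psi'$, we have $\Psi'(y)\le e^{\gamma\abs{y-x}}\Psi'(x)$. By~\eqref{eq:sym}, there is therefore a constant $C_{0}$, depending only on $G$, such that
\begin{equation}\label{eq:weight}
  Q(m,\Psi_{z})\le C_{0}\iint_{x\le y}\Psi_{z}'(x)\,e^{-\gamma(y-x)}\,m(dx)\,m(dy).
\end{equation}

\begin{lem}\label{lem:decay}
Let $c\ge C_{0}\delta>0$, $r_{n}\to\infty$ and $t_{n}-r_{n}\to\infty$. Suppose that
\begin{gather}
  m_{\tau}\big((x_{n}-2c(t_{n}-\tau),\infty)\big)\le\delta\qquad\text{for }r_{n}\le\tau\le t_{n},\label{eq:barrier}\\
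  m_{r_{n}}\big((x_{n}-\tfrac32c(t_{n}-r_{n}),\infty)\big)\to0 .\label{eq:start}
\end{gather}
Then every limit along $(t_{n},x_{n})$ is leading and satisfies~\eqref{eq:decay}, with $2c$ in place of $c$.
\end{lem}

\begin{proof}
Fix $t\le0$ and $X\in\RR$. For $r_{n}\le\tau\le t_{n}+t$, put
\[
  y(\tau)=x_{n}-2c(t_{n}-\tau),\qquad z(\tau)=x_{n}+X-c(t_{n}+t-\tau).
\]
By~\eqref{eq:weight},
\[
  \frac{d}{d\tau}\pair{m_{\tau}}{\Psi_{z}}\le\int\Psi_{z}'(x)\big(C_{0}m_{\tau}([x,\infty))-c\big)m_{\tau}(dx)+C\err .
\]
The integrand is nonpositive for $x>y(\tau)$, by~\eqref{eq:barrier}. For $x\le y(\tau)$ we have
\[
  \Psi_{z}'(x)\le\gamma e^{\gamma(y-z)}=\gamma e^{-\gamma(X-2ct)}e^{-\gamma c(t_{n}+t-\tau)} .
\]
Moreover $\pair{m_{r_{n}}}{\Psi_{z(r_{n})}}\to0$ by~\eqref{eq:start}, because $z(r_{n})$ exceeds the end point in~\eqref{eq:start} by an amount which tends to infinity. Integrating in $\tau$ and using $\Psi\ge1/2$ on $[0,\infty)$, we obtain
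\[
  \limsup_{n\to\infty}m^{n}_{t}([X,\infty))\le2C_{0}P^{2}c^{-1}e^{-\gamma(X-2ct)} .
\]
Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formation}]
(i) Choose $\delta>0$ so small that $c:=C_{0}\delta$ satisfies $P(3c+\delta)<E_{\infty}(m)$. Let
\[
  y(t)=\inf\{x: m_{t}((x,\infty))\le\delta\},\qquad Y(t)=y(t)-2ct .
\]
By narrow continuity, $Y$ is bounded above on bounded time intervals. By Lemma~\ref{lem:virial}, $y(t)\ge3ct$ for arbitrarily large $t$, so $Y$ is not bounded above. Put $r_{n}=T+n$. Taking near-maximizers of $Y$ on long intervals, we find $t_{n}\ge r_{n}+n$ with
\[
  \sup_{[T,t_{n}]}Y\le Y(t_{n})+1,\qquad m_{r_{n}}\big((Y(t_{n}),\infty)\big)\le1/n .
\]
Then~\eqref{eq:barrier} and~\eqref{eq:start} hold with $x_{n}=y(t_{n})+1$. Thus a limit $\mu$ along $(t_{n},x_{n})$ is leading. It is not zero, since $m^{n}_{0}([-1,\infty))\ge\delta$. By Theorem~\ref{thm:rigidity} it has a front of positive mass. Hence $a$-sequences exist for some $a>0$. The supremum $p$ of these numbers $a$ is at most $P$, and a diagonal argument produces a $p$-sequence.

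(ii) Let $\mu$ be a limit along a $p$-sequence. Then $\alpha(t)\ge\alpha(0)\ge p$ for $t\ge0$, while $\alpha(t)\le p$ by the maximality of $p$. By~\eqref{eq:alpha}, $\beta(t)=0$ for almost all $t>0$. As $k>0$, at these times the whole mass sits at the front. By Lemma~\ref{lem:flow} and the conservation of mass, $\mu_{t}=p\,\delta_{b(t)}$ for all $t$, and then $\dot b=p$.
\end{proof}

\section{Persistence of the leading soliton}
\label{sec:emission}

We assume here that $E_{\infty}(m)>0$, and $p$ denotes the number given by Theorem~\ref{thm:formation}. That theorem does not exclude that the soliton loses its mass slowly and is replaced by another one later. Our aim is to rule this out.

\begin{thm}\label{thm:emission}
There is a piecewise affine path $q$, defined for large $t$, such that
\[
  \dot q(t)\to p,\qquad m_{t}(q(t)+\cdot)\to p\,\delta_{0}\ \text{ vaguely},\qquad m_{t}((q(t)+1,\infty))\to0
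\]
as $t\to\infty$, and such that $(1-\chi(\cdot-q))\,m$ is an asymptotic solution.
\end{thm}

We say that a point $(t,x)$ is \emph{$\eta$-close} if $t\ge1/\eta$ and
\[
  m_{t}([x-\eta,x+\eta])\ge p-\eta,\qquad m_{t}([x-1/\eta,\infty))\le p+\eta .
\]
These conditions become weaker as $\eta$ increases. For $\eta\le1$ they imply
\begin{equation}\label{eq:dust}
  m_{t}\big([x-1/\eta,\infty)\setminus[x-\eta,x+\eta]\big)\le2\eta .
\end{equation}
By Theorem~\ref{thm:formation}, a sequence is a $p$-sequence if and only if, for each $\eta>0$, its terms are eventually $\eta$-close. Let $\omega(t)>0$ be the infimum of all $\eta$ for which some point $(t,x)$ is $\eta$-close, and choose $X(t)$ such that $(t,X(t))$ is $2\omega(t)$-close. A Lipschitz path $q$ is an \emph{$\eta$-track} if $\abs{\dot q-p}\le\eta$ and all the points $(t,q(t))$ are $\eta$-close.

\begin{lem}\label{lem:track}
For each $\eta>0$ there is an $\varepsilon>0$ with the following property. If $\omega(t)\le\varepsilon$, then the affine path of slope $p$ starting at $(t,X(t))$ is an $\eta$-track on $[t,t+1]$. If also $\omega(t+1)\le\varepsilon$, then so is the affine path joining $(t,X(t))$ to $(t+1,X(t+1))$.
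\end{lem}

\begin{proof}
We may assume $\eta<\min(1,p)$, and we put $\eta'=\eta/3$. If $(t_{n},x_{n})$ is a $p$-sequence and $(\tau_{n})$ is bounded, then $(t_{n}+\tau_{n},x_{n}+p\tau_{n})$ is a $p$-sequence, by Lemma~\ref{lem:compact} and Theorem~\ref{thm:formation}. Hence there is an $\varepsilon\le\eta'/2$ such that $\omega(t)\le\varepsilon$ implies that $(t+\tau,X(t)+p\tau)$ is $\eta'$-close for all $\tau\in[0,1]$. This is the first assertion.

By~\eqref{eq:dust}, two $\eta'$-close points with the same time are at distance at most $2\eta'$. Thus $\omega(t+1)\le\varepsilon$ implies $\abs{X(t+1)-X(t)-p}\le2\eta'$. An $\eta'$-close point which is shifted in space by at most $2\eta'$ is $\eta$-close, and the second assertion follows.
\end{proof}

The next lemma is the central estimate. Mass which the soliton leaves behind carries little energy, whereas mass which it receives from behind comes with much energy. A suitable combination of energy and mass increases in both processes.

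\begin{lem}\label{lem:lyapunov}
There are constants $\eta_{0},\theta,c_{0},C>0$ and $\lambda\in(0,2p-\eta_{0})$, and a function $\zeta\in C^{3}_{b}(\RR)$ with $\zeta(0)=0$, such that the following holds. Along every $\eta_{0}$-track $q$, with the notation~\eqref{eq:cut}--\eqref{eq:forces}, the function
\[
  L:=E(\nu)-\lambda\abs{\nu}-\theta\pair{\nu}{\zeta(\cdot-q)}
\]
satisfies
\begin{equation}\label{eq:lyapunov}
  L\le\abs{\nu}^{2}-\lambda\abs{\nu},\qquad
  \dot L\ge c_{0}\big(\norm{f^{\rho}}+\norm{h^{\rho}}\big)-C\err .
\end{equation}
\end{lem}

\begin{proof}
Let $q$ be an $\eta$-track with $\eta\le\min(1/4,p/2)$. We measure the space variable from $q(t)$, so that $\nu$ lives on $[-3,\infty)$ and $\rho$ on $(-\infty,-2]$. Constants depend only on $G$, $\chi$, $p$ and $P$, and $o(1)$ denotes a quantity which tends to $0$ with $\eta$, uniformly in everything else.

(1) By~\eqref{eq:dust} we have $v=pG+o(1)$ on $\RR$, and $\int e^{3\gamma z}\rho(dz)=o(1)$. The latter gives
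\begin{equation}\label{eq:wsmall}
  (w+\abs{w_{x}})(x)\le\int(G+\abs{G'})(x-z)\,\rho(dz)\le o(1)\,e^{-\gamma\abs{x}},\qquad x\ge-3 .
\end{equation}
In particular $u=pG+o(1)$ on $[-3,\infty)$.

Choose an integer $d\ge4$ with $KP/(d\gamma)\le p\,g(1/2)/4$. Let $\zeta$ be the odd function which vanishes on $[0,1/2]$ and equals $(1-e^{-\gamma(x-1/2)})^{d}$ for $x\ge1/2$. Then $e^{\gamma x}\zeta'(x)$ is nondecreasing on $[0,\infty)$, and
\begin{equation}\label{eq:zeta}
  e^{-\gamma(\abs{x}-1/2)}\abs{\zeta(x)}\le\frac{\zeta'(x)}{d\gamma}\quad(x\in\RR),\qquad
  e^{-\gamma\abs{x}}\le C\zeta'(x)\quad(\abs{x}\ge1).
\end{equation}
We shall control the three nonnegative quantities
\[
  D_{0}=\pair{m}{\chi'},\qquad D_{1}=\pair{\nu}{\zeta'},\qquad
  D_{2}=\int_{[-1,1]}\int k(x-z)\,\rho(dz)\,\nu(dx).
\]

(2) Testing~\eqref{eq:weak} with $\chi\zeta$, we get
\begin{multline*}
  \frac{d}{dt}\pair{\nu}{\zeta}=\pair{\nu}{\zeta'(u-\dot q)}+\pair{m}{\chi'\zeta\,(u-\dot q)}\\
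  -\pair{\nu}{\zeta w_{x}}-\pair{\nu}{\zeta v_{x}}+O(\err).
\end{multline*}
The first term is at most $-(p\,g(1/2)-o(1))D_{1}$, and the second is at most $CD_{0}$. The third is $o(1)D_{1}$, by~\eqref{eq:wsmall} and~\eqref{eq:zeta}. For the fourth we use~\eqref{eq:sym} and write $\zeta=\zeta_{+}-\zeta_{-}$. If $x<y$ and $y>1/2$, then
\[
  \big(\zeta_{+}(y)-\zeta_{+}(x)\big)\,k(y-x)\le
  \begin{cases}
    K(d\gamma)^{-1}\zeta'(y), & x\le1/2,\\
    K\gamma^{-1}\zeta'(y), & x>1/2 .
  \end{cases}
\]
The first case follows from~\eqref{eq:zeta}, and the second from the monotonicity of $e^{\gamma x}\zeta'(x)$. The reflected estimate holds for $\zeta_{-}$. Since $\nu(\{\abs{x}>1/2\})\le2\eta$, the fourth term is at most $(KP/(d\gamma)+o(1))D_{1}$. For small $\eta$ we conclude that
\begin{equation}\label{eq:step2}
  \frac{d}{dt}\pair{\nu}{\zeta}\le-\tfrac12\,p\,g(1/2)\,D_{1}+C_{1}D_{0}+C\err .
\end{equation}

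(3) Let $\lambda=p\,(G(1)+G(2))<2p$. Lemma~\ref{lem:energy} and~\eqref{eq:forces} give
\begin{multline*}
  \frac{d}{dt}\big(E(\nu)-\lambda\abs{\nu}\big)=\pair{m}{\chi'(\dot q-u)(\lambda-2v)}\\
  -\pair{\nu}{w_{x}(2v-\lambda)}+2\pair{\nu}{wv_{x}}+O(\err).
\end{multline*}
On $[-3,-2]$ we have $\dot q-u\ge p\,g(2)-o(1)$ and $\lambda-2v\ge p(G(1)-G(2))-o(1)$. So the first term is at least a positive multiple of $D_{0}$.

On $[-1,1]$ we have $2v-\lambda\ge p(G(1)-G(2))-o(1)$, and this interval contributes at least a positive multiple of $D_{2}$ to the second term. The rest of the second term is $o(1)D_{1}$, by~\eqref{eq:wsmall} and~\eqref{eq:zeta}.

By~\eqref{eq:sym}, the third term equals
\[
  2\iint_{x<y}\big(w(x)-w(y)\big)k(y-x)\,\nu(dx)\,\nu(dy).
\]
The function $w$ is nonincreasing on $[-2,\infty)$, so the pairs with $x\ge-2$ give a nonnegative contribution. The other pairs give $o(1)\,\nu([-3,-2))$, which is $o(1)D_{1}$. Altogether, for some $c_{1}>0$,
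\begin{equation}\label{eq:step3}
  \frac{d}{dt}\big(E(\nu)-\lambda\abs{\nu}\big)\ge c_{1}(D_{0}+D_{2})-o(1)D_{1}-C\err .
\end{equation}

(4) Fix $\theta>0$ with $\theta C_{1}\le c_{1}/2$ and $\theta\le p\,g(1/4)$, and then take $\eta\le\eta_{0}$ with $\eta_{0}$ small. By~\eqref{eq:step2} and~\eqref{eq:step3},
\[
  \dot L\ge c_{2}(D_{0}+D_{1}+D_{2})-C\err
\]
with $c_{2}>0$. On the other hand, \eqref{eq:forces} shows that
\[
  \norm{f^{\rho}}+\norm{h^{\rho}}\le C(D_{0}+\err)+\iint(G+\abs{G'})(x-z)\,\rho(dz)\,\nu(dx).
\]
For $\abs{x}\le1$ we have $x-z\ge1$, where $G\le Ck$ by~\eqref{eq:k1}. This part of the integral is thus at most $CD_{2}$. The part with $\abs{x}>1$ is at most $CD_{1}$, by~\eqref{eq:wsmall} and~\eqref{eq:zeta}. This proves the second inequality in~\eqref{eq:lyapunov}. The first follows from
\begin{align*}
  \abs{\nu}^{2}-E(\nu)&=\iint g(x-y)\,\nu(dx)\,\nu(dy)\\
  &\ge2(p-\eta)\,g(1/4)\,\nu(\{\abs{x}\ge1/2\})\ge\theta\abs{\pair{\nu}{\zeta}} .\qedhere
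\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:emission}]
Put $c=p/4$. Fix $\eta\le\min(\eta_{0},1,p/2)$ with $2C_{0}\eta\le c$ and $\eta<c/(K+1)$, and let $\varepsilon$ be given by Lemma~\ref{lem:track}. By Theorem~\ref{thm:formation} there are times $r_{n}\to\infty$ with $\omega(r_{n})\to0$.

(i) Let $N_{n}\ge0$ be integers such that $\omega(r_{n}+i)\le\varepsilon$ for $i=0,\dots,N_{n}$, and put $t_{n}=r_{n}+N_{n}+1$. We claim that $\omega(t_{n})\to0$.

It suffices to prove this along a subsequence of any given subsequence. If $(N_{n})$ is bounded, the claim follows from Lemma~\ref{lem:track}. So assume that $N_{n}\to\infty$. Lemma~\ref{lem:track} provides $\eta$-tracks $q_{n}$ on $[r_{n},t_{n}]$ with $q_{n}(r_{n})=X(r_{n})$. Since $(r_{n},X(r_{n}))$ is a $p$-sequence, the corresponding functions $L$ satisfy $L(r_{n})\to p^{2}-\lambda p$. By~\eqref{eq:lyapunov} and the summability of $\err$, there are $\delta_{n}\to0$ such that
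\[
  (\abs{\nu}-p)(\abs{\nu}+p-\lambda)\ge-\delta_{n}\qquad\text{on }[r_{n},t_{n}].
\]
The second factor is at least $2p-\eta-\lambda>0$. Therefore
\begin{equation}\label{eq:nomassloss}
  \liminf_{n\to\infty}\ \inf_{r_{n}\le t\le t_{n}}m_{t}([q_{n}(t)-3,\infty))\ge p .
\end{equation}

Let $x_{n}=q_{n}(t_{n})+1$. Since $\dot q_{n}\ge2c$, estimate~\eqref{eq:dust} gives~\eqref{eq:barrier} with $\delta=2\eta$. Condition~\eqref{eq:start} holds because $(r_{n},q_{n}(r_{n}))$ is a $p$-sequence. After extraction, we obtain a leading limit $\mu$ along $(t_{n},x_{n})$ which satisfies~\eqref{eq:decay} with speed $2c$. We may also assume that $q_{n}(t_{n}+t)-x_{n}\to\bar q(t)$ for all $t\le0$. By~\eqref{eq:nomassloss} and~\eqref{eq:dust},
\[
  \mu_{t}([\bar q(t)-3,\infty))\ge p,\qquad\mu_{t}((\bar q(t)+1,\infty))\le2\eta,\qquad t\le0 .
\]
By Theorem~\ref{thm:rigidity}, $\mu$ has a front $b(t)$ of mass $\alpha(t)\ge2c/(K+1)>2\eta$. Hence $b\le\bar q+1$, and so $\mu_{t}([b-4,b])\ge p$. It follows that
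\[
  (G*\mu_{t})(b(t))\ge\alpha(t)+G(4)\,\big(p-\alpha(t)\big).
\]
Taking the lower limit as $t\to-\infty$ and using~\eqref{eq:rigidity}, we find $\alpha_{-}\ge p$. Thus $\alpha(0)\ge p$, and $(t_{n},x_{n}+b(0))$ is a $p$-sequence. This proves the claim.

(ii) For all large $n$ we have $\omega(r_{n}+i)\le\varepsilon$ for every integer $i\ge0$. Indeed, otherwise we could apply (i) with $N_{n}+1$ the first index at which this fails, and reach a contradiction. Hence (i) applies to an arbitrary sequence $(N_{n})$, which means that $\sup_{i\ge0}\omega(r_{n}+i)\to0$. By Lemma~\ref{lem:track}, $\omega(t)\to0$ as $t\to\infty$.

(iii) Let $q$ interpolate the values of $X$ at the large integers. By Lemma~\ref{lem:track}, for every $\eta'>0$ it is an $\eta'$-track on some half-line. This gives the three limits in the statement. The function $L$ is bounded along $q$, so~\eqref{eq:lyapunov} shows that $\norm{f^{\rho}}+\norm{h^{\rho}}$ is summable on a half-line. Thus $\rho$ is an asymptotic solution.
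\end{proof}

\section{Resolution into solitons}
\label{sec:resolution}

Theorem~\ref{thm:emission} can be applied again to what is left behind the leading soliton. This leads to the following result.

\begin{thm}\label{thm:asymptotic}
Let $m$ be an asymptotic solution. There are a sequence $p_{1}\ge p_{2}\ge\dots>0$, possibly finite or empty, and piecewise affine paths $q_{j}$ for which assertions \emph{(a)} and \emph{(b)} of Theorem~\ref{thm:general} hold. Moreover $\sum p_{j}\le P_{\infty}(m)$ and $\sum p_{j}^{2}=E_{\infty}(m)$.
\end{thm}

\begin{proof}
Put $\rho^{0}=m$, and let $P$ bound its mass. If $E_{\infty}(\rho^{j-1})=0$ we stop. Otherwise Theorem~\ref{thm:emission}, applied to $\rho^{j-1}$, provides $p_{j}$ and $q_{j}$, and we set
\[
  \nu^{j}=\chi(\cdot-q_{j})\,\rho^{j-1},\qquad\rho^{j}=\rho^{j-1}-\nu^{j}.
\]
These measures are defined for large $t$, and we extend $q_{j}$ affinely to earlier times. The path $\rho^{j}$ is an asymptotic solution supported in $(-\infty,q_{j}]$. As $t\to\infty$,
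\[
  \nu^{j}(q_{j}+\cdot)\to p_{j}\delta_{0}\ \text{ narrowly},\qquad\rho^{j}(q_{j}+\cdot)\to0\ \text{ vaguely}.
\]
Since $\rho^{j}$ has mass close to $p_{j+1}$ near $q_{j+1}$, we get $q_{j}-q_{j+1}\to\infty$, and hence $p_{j}\ge p_{j+1}$. Assertion (a) follows. We also have
\[
  P_{\infty}(\rho^{j-1})=p_{j}+P_{\infty}(\rho^{j}),\qquad E_{\infty}(\rho^{j-1})=p_{j}^{2}+E_{\infty}(\rho^{j}).
\]
In particular $\sum p_{j}\le P_{\infty}(m)$. If the process does not stop, then $p_{j}\to0$. Since $\rho^{j}_{t}$ is supported in $(-\infty,2p_{j}t]$ for large $t$, Lemma~\ref{lem:virial} gives $E_{\infty}(\rho^{j})\le2Pp_{j}\to0$. In either case $\sum p_{j}^{2}=E_{\infty}(m)$.

Let $U(t)=u(t)-\sum p_{j}G(\cdot-q_{j}(t))$. For each $j$ we have $G*\nu^{j}-p_{j}G(\cdot-q_{j})\to0$ in $L^{2}$, because translations are continuous in $L^{2}$. Moreover $\norm{G*\rho^{n}}_{L^{2}}^{2}\lesssim E(\rho^{n})$ by~\eqref{eq:schur}. Hence, for each $n$,
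\[
  \limsup_{t\to\infty}\norm{U(t)}_{L^{2}}\lesssim E_{\infty}(\rho^{n})^{1/2}+\sum_{j>n}p_{j},
\]
so that $U(t)\to0$ in $L^{2}$. Finally $|\widehat{U}(t,\xi)|\le2P|\widehat{G}(\xi)|$. If $G\in H^{\sigma}$, the high frequencies of $U(t)$ are therefore uniformly small in $H^{\sigma}$, and (b) follows.
\end{proof}

\begin{prop}\label{prop:infinite}
If a nonzero solution $m$ on $[0,\infty)$ produces only finitely many solitons, then $m_{0}$ has an atom.
\end{prop}

\begin{proof}
Let $N\ge1$ be the number of solitons, so that $E(\rho^{N}_{t})\to0$, and fix $0<c<p_{N}$. By~\eqref{eq:weight} and~\eqref{eq:schur}, we have for large $t$
\[
  \frac{d}{dt}\pair{\rho^{N}}{\Psi_{ct}}\le-\frac{c}{2}\pair{\rho^{N}}{\Psi_{ct}'}+C\err_{N},
\]
where $\err_{N}$ is the size of the force driving $\rho^{N}$. Thus $\pair{\rho^{N}}{\Psi'_{ct}}$ is summable in time. It tends to $0$ by~\eqref{eq:schur}. Since $m-\rho^{N}$ is supported in $[q_{N}-3,\infty)$ for large $t$, the function
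\[
  I(t)=\int e^{-\gamma\abs{x-ct}}\,m_{t}(dx)
\]
is also summable and tends to $0$.

Now cut $m$ along $q(t)=ct$ as in~\eqref{eq:cut}. By Lemma~\ref{lem:energy} and~\eqref{eq:forces},
\[
  \frac{d}{dt}E(\rho)=2\pair{m}{\chi'(c-u)w}+2\pair{\rho}{vw_{x}-v_{x}w}.
\]
On the support of $\chi'$ we have $u\lesssim I$, so the first term is nonnegative for large $t$. On the support of $\rho$ we have $v+\abs{v_{x}}\lesssim I$, and $\pair{\rho}{w+\abs{w_{x}}}\lesssim E(\rho)$ by~\eqref{eq:schur}. Hence
\[
  \frac{d}{dt}E(\rho)\ge-CI\,E(\rho)
\]
on some half-line $[t_{1},\infty)$. But $\rho\le\rho^{N}$ for large $t$, so $E(\rho_{t})\to0$. Gronwall's lemma forces $\rho_{t}=0$, and therefore $\supp m_{t}\subset[ct-3,\infty)$, for all $t\ge t_{1}$.

Equation~\eqref{eq:euler} is invariant under $(t,x)\mapsto(-t,-x)$. So the reflection of $m_{t_{1}-t}$, $t\le0$, is a solution, and it satisfies~\eqref{eq:decay}. By Theorem~\ref{thm:rigidity} the measure $m_{t_{1}}$ has an atom, and by Lemma~\ref{lem:flow} so has $m_{0}$.
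\end{proof}

Theorem~\ref{thm:general} is the combination of Theorem~\ref{thm:asymptotic}, Lemma~\ref{lem:energy} and Proposition~\ref{prop:infinite}. To allow a change of sign, we show that the two parts of the momentum decouple. In what follows $G=G_{s}$, and $m$ is the positive multiple of $\Lambda^{2s}u$ for which $u=G*m$. We write $m=m^{+}-m^{-}$ and $u^{\pm}=G*m^{\pm}$.

\begin{prop}\label{prop:sign}
Under the assumptions of Theorem~\ref{thm:main}, the geodesic exists for all $t\ge0$, and both $m^{+}$ and the reflection of $m^{-}$ are asymptotic solutions.
\end{prop}

\begin{proof}
(i) Along the geodesic of Theorem~\ref{thm:local} we have $(m\circ\varphi)\,\varphi_{x}^{2}=m_{0}$. Thus $m$ stays in $L^{1}$, the measure $m^{-}$ stays to the left of $m^{+}$, and
\[
  \frac{d}{dt}\pair{m^{\pm}}{\psi}=\pair{m^{\pm}}{u\psi'-u_{x}\psi},\qquad\psi\in C^{1}_{b}(\RR).
\]
Taking $\psi=1$, we get
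\[
  \frac{d}{dt}\abs{m^{+}}=\frac{d}{dt}\abs{m^{-}}=-J,\qquad J:=\iint k(x-y)\,m^{+}(dx)\,m^{-}(dy)\ge0 .
\]
Hence $\norm{u_{x}}_{\infty}\le K\norm{m_{0}}_{L^{1}}$, the geodesic exists for all $t\ge0$, and $\int_{0}^{\infty}J\,dt<\infty$. The path $m^{+}$ is driven by $f=u^{-}_{x}m^{+}$ and $h=-u^{-}m^{+}$, and $\norm{f}=J$. It remains to show that
\begin{equation}\label{eq:interaction}
  \int_{0}^{\infty}\pair{m^{+}}{u^{-}}dt<\infty .
\end{equation}
The statement on $m^{-}$ will then follow from the symmetry $m(t,x)\mapsto-m(t,-x)$.

(ii) We may assume that $z_{0}$ is finite. Let $z(t)$ be the trajectory starting at $z_{0}$, and put
\[
  \Theta(\ell)=\int_{\ell}^{\infty}\frac{G(r)}{g(r)}\,dr,\qquad V(t)=\pair{m^{+}}{\Theta(\cdot-z)}\ge0 .
\]
By Lemma~\ref{lem:bessel}, $\Theta(\ell)+\ell\abs{\Theta'(\ell)}\lesssim1/\ell$. The smooth function $m_{0}$ vanishes at $z_{0}$. So $V$ is finite, and we may differentiate it in Lagrangian coordinates:
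\[
  \dot V=-\pair{m^{+}}{\Theta(\cdot-z)\,u_{x}}-\int\frac{G(x-z)}{g(x-z)}\,\big(u(x)-u(z)\big)\,m^{+}(dx).
\]
The first term is nonpositive. For the contribution of $u^{+}$ this follows from~\eqref{eq:sym}, as $\Theta$ is decreasing. For that of $-u^{-}$ it follows from $u^{-}_{x}\le0$ on $(z,\infty)$.

For the second term, we use that log-concavity implies $G(a+a')\le G(a)G(a')$ for $a,a'\ge0$. After symmetrization, the contribution of $u^{+}$ is minus the integral against $m^{+}\otimes m^{+}$, over the pairs $(z+a,z+a')$ with $0<a<a'$, of
\[
  \frac{G(a)}{g(a)}\big(G(a'-a)-G(a')\big)+\frac{G(a')}{g(a')}\big(G(a'-a)-G(a)\big).
\]
The first summand is at least $G(a)G(a'-a)\ge G(a')$. The second is at least $-G(a')$, because $G(a'-a)-G(a)\ge G(a')-1$. This contribution is therefore nonpositive. Finally, $u^{-}(x)\le G(x-z)\,u^{-}(z)$ for $x>z$, which gives
\[
  \frac{G(x-z)}{g(x-z)}\big(u^{-}(z)-u^{-}(x)\big)\ge G(x-z)\,u^{-}(z)\ge u^{-}(x).
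\]
Altogether $\dot V\le-\pair{m^{+}}{u^{-}}$, and~\eqref{eq:interaction} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Theorem~\ref{thm:asymptotic} to the two asymptotic solutions of Proposition~\ref{prop:sign}. The first gives the solitons with $p_{j}>0$. After reflection, the second gives those with $p_{j}<0$. With Lemma~\ref{lem:bessel}, this proves~\eqref{eq:resolution} and the properties of the paths $q_{j}$.

Since $s<2s-\frac12$, the convergence holds in $H^{s}$. The norm $\norm{u}_{H^{s}}$ is constant and the solitons become orthogonal in $H^{s}$, which yields the identity for $\sum p_{j}^{2}$. In particular there is at least one soliton, and $u(t,q_{j}(t)+\cdot)$ converges weakly in $L^{2}$ to $p_{j}G_{s}$. If $\sigma\ge2s-\frac12$, then $G_{s}\notin H^{\sigma}$, so $\norm{u(t)}_{H^{\sigma}}$ cannot stay bounded along any sequence $t_{n}\to\infty$. The last assertion is Proposition~\ref{prop:infinite}.
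\end{proof}

\begin{rem}
In Theorem~\ref{thm:general} we have $p_{1}\ge E(m_{0})/\abs{m_{0}}$, and hence
\[
  \sum_{j\ge2}p_{j}\le\abs{m_{0}}-E(m_{0})/\abs{m_{0}} .
\]
The right-hand side tends to $0$ when $m_{0}\to p\,\delta_{0}$ narrowly. The theorem thus contains the asymptotic stability of a single soliton among nonnegative momenta.
\end{rem}

\begin{rem}\label{rem:sign}
Let $s>3/2$, and let $m_{0}\ne0$ be smooth, odd, compactly supported and nonpositive on $(0,\infty)$. The geodesic is global~\cite{BEK}, and $m$ remains odd with the same signs. For $x>0$ we have
\[
  u(t,x)=\int_{0}^{\infty}\big(G_{s}(x-y)-G_{s}(x+y)\big)\,m(t,y)\,dy\le0,
\]
so $m$ stays supported in a fixed compact interval. It is bounded in $H^{-s}$, and hence $u(t,x)\to0$ as $\abs{x}\to\infty$, uniformly in $t\ge0$. No soliton escapes, although $\norm{u}_{H^{s}}$ is constant. Thus~\eqref{eq:resolution} can fail without~\eqref{eq:sign}.
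\end{rem}

\appendix

\section{Regularization}
\label{app}

Let $J_{\varepsilon}$ be a Friedrichs mollifier with an even kernel, and put $G^{\varepsilon}=J_{\varepsilon}G$ and $u^{\varepsilon}=G^{\varepsilon}*m$. As $\varepsilon\to0$, we have $G^{\varepsilon}\to G$ uniformly. Moreover $(G^{\varepsilon})'\to G'$ boundedly and at every point, since at the origin both functions vanish. Hence $u^{\varepsilon}\to u$ uniformly, and $u^{\varepsilon}_{x}\to u_{x}$ boundedly and everywhere.

\begin{proof}[Proof of Lemma~\ref{lem:energy}]
The first identity is~\eqref{eq:weak} with $\psi=1$. For the second, note that $t\mapsto u^{\varepsilon}(t)$ is continuous in $C^{1}_{b}$ and that
\[
  \pair{m_{t}}{u^{\varepsilon}(t)}-\pair{m_{\tau}}{u^{\varepsilon}(\tau)}=\pair{m_{t}-m_{\tau}}{u^{\varepsilon}(t)+u^{\varepsilon}(\tau)} .
\]
Summing over finer and finer partitions and using~\eqref{eq:weak}, we obtain, in integrated form,
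\[
  \frac{d}{dt}\pair{m}{u^{\varepsilon}}=2\pair{m}{uu^{\varepsilon}_{x}-u_{x}u^{\varepsilon}}+2\pair{f}{u^{\varepsilon}}+2\pair{h}{u^{\varepsilon}_{x}} .
\]
We let $\varepsilon\to0$ by dominated convergence. The first term on the right disappears.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
Fix $t$ and $\psi\in C^{1}_{b}(\RR)$. Let $\varphi^{\varepsilon}$ be the flow of $u^{\varepsilon}$, and put $\psi^{\varepsilon}(\tau,\cdot)=\psi\circ\varphi^{\varepsilon}_{t}\circ(\varphi^{\varepsilon}_{\tau})^{-1}$. Then $\partial_{\tau}\psi^{\varepsilon}+u^{\varepsilon}\partial_{x}\psi^{\varepsilon}=0$. Since $\abs{u^{\varepsilon}_{x}}\le K\abs{m_{0}}$, the derivative $\partial_{x}\psi^{\varepsilon}$ is bounded uniformly in $\varepsilon$ on bounded time intervals. Testing~\eqref{eq:weak} with $\psi^{\varepsilon}$ and letting $\varepsilon\to0$ gives
\[
  \pair{m_{t}}{\psi}=\pair{m_{0}}{\psi\circ\varphi_{t}}-\int_{0}^{t}\pair{m_{\tau}}{u_{x}(\tau,\cdot)\,\psi\circ\varphi_{t}\circ\varphi_{\tau}^{-1}}d\tau .
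\]
The image $\tilde m_{t}$ of $m_{t}$ under $\varphi_{t}^{-1}$ therefore satisfies
\[
  \tilde m_{t}=m_{0}-\int_{0}^{t}u_{x}(\tau,\varphi_{\tau}(\cdot))\,\tilde m_{\tau}\,d\tau .
\]
The coefficient is a bounded Borel function. By Gronwall's lemma in the total variation norm, this linear equation has only one locally bounded solution, namely the measure in the statement.
\end{proof}

\end{document}
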